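\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mypara}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Minimizing symmetric submodular functions in parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finding a nontrivial minimizer of a symmetric submodular function generalizes the global minimum cut problem in graphs and hypergraphs. Known algorithms for it either build greedy orderings one element at a time or call general submodular minimization, which needs $\tilde\Omega(n^{1/3})$ rounds of polynomially many value queries on a ground set of size $n$. We prove that the symmetric problem needs exponentially fewer rounds.
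\begin{itemize}
\item An exact nontrivial minimizer of any real-valued symmetric submodular function can be found with high probability in $O(\log n)$ rounds of polynomially many queries. The problem is in RNC whenever the function can be evaluated in NC. The same bounds hold for listing all extreme sets and for minimizing over a hereditary family.
\item Random contraction extends to all symmetric submodular functions. Fix a cut that is cheaper than every singleton. One batch of $O(n^3)$ queries, chosen independently of the function, gives with constant probability a contraction that keeps this cut and shrinks the ground set by a constant factor.
\item With polynomially many queries, $\Omega(\sqrt{\log n})$ rounds are necessary, even to decide whether the minimum is zero.
\end{itemize}
The algorithm rests on an inequality that compares the function with an explicit hypergraph read off from an ordering of the ground set. A random ordering takes the place of the greedy one.
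\end{abstract}

\section{Introduction}

Let $V$ be a set of $n$ elements. A function $f:2^V\to\mathbb R$ is \emph{submodular} if $f(A)+f(B)\ge f(A\cap B)+f(A\cup B)$ for all $A,B\subseteq V$. It is \emph{symmetric} if $f(A)=f(V\setminus A)$ for all $A$. A \emph{cut} is a nonempty proper subset of $V$. A \emph{mincut} is a cut of least value, and $\lambda(f)$ denotes that value. Examples of symmetric submodular functions include the cut functions of capacitated graphs and hypergraphs, the connectivity functions of matroids, and the mutual information between a set of random variables and its complement.

We access $f$ through a value oracle. An algorithm works in \emph{rounds}, and the queries of a round may depend only on the answers from earlier rounds. One round of $2^n$ queries finds a mincut. We ask how many rounds are needed when the number of queries is polynomial.

For graphs, parallel complexity separates global cuts from $s$-$t$ cuts. Maximum flow with binary capacities is P-complete \cite{GSS}. In contrast, Karger's random contraction algorithm puts global mincut in RNC \cite{Karger}, and Karger and Motwani put it in NC \cite{KM}. Random contraction has since been extended to hypergraphs of arbitrary rank \cite{GKP,CXY,FPZ}. All these algorithms sample from an explicit list of edges, and an oracle does not provide one.

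The technique that has carried over to oracles is the ordering method of Nagamochi and Ibaraki \cite{NI}. Queyranne \cite{Queyranne} used it to find a mincut of any symmetric submodular function with $O(n^3)$ queries. Chekuri and Xu \cite{CX} showed that in hypergraphs such orderings also give sparsifiers, fast approximations and a representation of all mincuts. Xu \cite{Xu} recently extended the last of these to symmetric submodular functions. These orderings are greedy: each element is selected only after the previous one is known.

The other known approach reduces to general submodular function minimization (SFM), through $n-1$ minimum $s$-$t$ cuts or through isolating cuts \cite{CQ,MN}. SFM can be solved in $\tilde O(n)$ rounds of polynomially many queries \cite{Jiang}. For integer values in $[-M,M]$ it can be solved in $\tilde O(n^{1/3}M^{2/3})$ rounds of $\mathrm{poly}(n,M)$ queries \cite{CGJS}. However, Chakrabarty, Chen and Khanna \cite{CCK} proved that SFM requires $\tilde\Omega(n^{1/3})$ rounds. Symmetry does not help with $s$-$t$ cuts, which remain as hard as SFM \cite{Queyranne}. We know of no earlier mincut algorithm for symmetric submodular functions with polynomially many queries and $n^{o(1)}$ rounds. This leads to two questions.

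\begin{itemize}
\item Is the parallel tractability of global mincut a consequence of symmetry and submodularity alone?
\item Is there a random contraction algorithm for functions that have no edges to sample?
\end{itemize}

\subsection{Overview of Results}

We answer both questions affirmatively.

\mypara{Mincut in logarithmically many rounds:}
A cut $S$ is \emph{extreme} if $f(Y)>f(S)$ for every nonempty $Y\subsetneq S$. Every inclusion-minimal mincut is extreme.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a value oracle for a symmetric submodular function on $n$ elements, finds a mincut and all extreme sets with probability at least $1-2^{-n}$. It makes $n^{O(1)}$ queries in $O(\log n)$ rounds. Its other computation takes $n^{O(1)}$ arithmetic operations and has polylogarithmic depth.
\end{theorem}

The answer is exact, and the bounds do not depend on the values of $f$. The exponent of $n$ is an absolute constant, but the one our proof gives is very large. The theorem classifies the parallel complexity of the problem and does not improve its sequential running time.

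\mypara{Random contraction from an oracle:}
Theorem~\ref{thm:main} follows by repeating the step below. A partition of $V$ \emph{preserves} a set $S$ if $S$ is a union of its parts.

\begin{theorem}\label{thm:contract}
There are absolute constants $\gamma>0$ and $N_0$ and a randomized algorithm \textsc{Contract} with the following property. Given a symmetric submodular $f$ and a set $U\subseteq V$ with $|U|\ge N_0$, it makes one round of $O(n^3)$ queries and returns a partition $\Pi$ of $V$. For every cut $S$ with $f(S)<\min_{v\in U}f(\{v\})$,
\[
\Pr\bigl[\,\Pi\text{ preserves }S\text{ and }|\Pi|\le n-\gamma|U|\,\bigr]\ge\gamma .
\]
\end{theorem}

The main difficulty is that the gap between $f(S)$ and the singleton values may be arbitrarily small. For example, adding a hyperedge $V$ of huge capacity leaves the mincuts unchanged and makes all cut values nearly equal. A multiplicative approximation of $f$ then says nothing about its minimizers. Such a contribution has to be removed exactly, although in a general function it need not appear as a separate summand.

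We take an ordering of $V$ and an interval $Q$ in it. Each element outside $Q$ changes the marginal values of the elements of $Q$. We treat the level sets of these changes as hyperedges and discard those that contain almost all of $Q$. Under a mild condition on how $S$ meets $Q$, the remaining hypergraph $H$ satisfies
\[
c(\delta_H(S))-\deg_H(v)\;\le\; f(S)-f(\{v\})+r(v)\qquad\text{for every }v\in S\cap Q .
\]
Here $c(\delta_H(S))$ is the capacity of the cut in $H$, and $r(v)$ is an error term that can be computed without knowing $S$. For a random ordering and a random interval, most $v$ have $r(v)$ small compared with $\deg_H(v)$, however small that degree is compared with $f(\{v\})$. Among these elements, either the ones of lowest degree all lie outside $S$ and can be merged, or the degrees are large enough for random contraction in $H$ to work.

\mypara{A lower bound:}
A graph or a hypergraph of bounded rank can be handled in one round, because its cut function is determined by its values on sets of bounded size. For general symmetric submodular functions the number of rounds is $(\log n)^{\Theta(1)}$.

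\begin{theorem}\label{thm:lower}
Suppose a randomized algorithm makes at most $2^{(\log n)^{O(1)}}$ queries to a symmetric submodular function $f$ with $f(\emptyset)=0$, and decides whether $\lambda(f)=0$ with probability at least $2/3$. Then it uses $\Omega(\sqrt{\log n})$ rounds.
\end{theorem}

The same bound follows for finding a cut whose value is within any finite factor of $\lambda(f)$.

\subsection{Other Related Work}

Nagamochi \cite{Nagamochi} computes all extreme sets with $O(n^3)$ queries, and Goemans and Soto \cite{GS} minimize over a hereditary family within the same bound. Iwata and Konno \cite{IK} give a unified treatment of ordering algorithms. All of these are sequential. Gurjar and Rathi \cite{GR} give RNC algorithms for submodular functions that come with a linear representation. Kenneth-Mordoch and Krauthgamer \cite{KK} study the tradeoff between rounds and cut queries in graphs. Chandrasekaran, Chekuri and Zhu \cite{CCZa} study random contraction in polymatroids. In their setting the ground set plays the role of the edge set, whereas here it is the vertex set.

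We borrow several ideas. Shrinking an instance by a constant factor with constant success probability is the scheme of \cite{KM}. Treating large hyperedges separately goes back to Ghaffari, Karger and Panigrahi \cite{GKP}. Merging the elements that cannot belong to the desired set appears in \cite{GS}. The degree count in Lemma~\ref{lem:sample} is Karger's, restricted to a subset of the vertices as in \cite{CCZb}. The lower bound follows the framework of \cite{BS,CCK}, in which each round reveals one more layer of a hidden random partition.

\section{Preliminaries}

Throughout, $f$ is symmetric and submodular. After subtracting a constant we have $f(\emptyset)=f(V)=0$. We write $v$ for $\{v\}$, $A+v$ for $A\cup\{v\}$, $A-v$ for $A\setminus\{v\}$, and $x^+$ for $\max(x,0)$.

For a partition $\Pi$ of $V$, the \emph{contraction} $f/\Pi$ has the parts of $\Pi$ as its ground set. Its value on a set of parts is the value of $f$ on their union. It is symmetric and submodular, and a query to it is one query to $f$.

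A set $e$ \emph{crosses} $S$ if it meets both $S$ and $V\setminus S$. In a hypergraph $H$ with capacities $c$, the set of edges crossing $S$ is $\delta_H(S)$. The total capacity of the edges containing $v$ is $\deg_H(v)$.

\mypara{Conditional adjacency:}
For pairwise disjoint $A,B,C\subseteq V$ define
\[
d(A,B\mid C)=\tfrac12\bigl(f(A\cup C)+f(B\cup C)-f(A\cup B\cup C)-f(C)\bigr).
\]
In a graph this is the capacity of the edges between $A$ and $B$. In general it behaves like conditional mutual information. It is symmetric in $A$ and $B$, it is nonnegative by submodularity, and $d(A,V\setminus A\mid\emptyset)=f(A)$. Expanding the definition gives the \emph{chain rule}
\[
d(A,B\cup B'\mid C)=d(A,B\mid C)+d(A,B'\mid C\cup B)
\]
for pairwise disjoint $A,B,B',C$. Splitting off an element $u\in B$ first or last, we get
\begin{equation}\label{eq:single}
d(A,B\mid C)\ge d(A,u\mid C)\qquad\text{and}\qquad d(A,B\mid C)\ge d(A,u\mid (C\cup B)-u).
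\end{equation}

\mypara{Quantiles and sampling:}
For $0<\alpha<1$, the \emph{$\alpha$-quantile} of a list of $h\ge1$ numbers is its $\lceil\alpha h\rceil$-th smallest entry. Fewer than $\alpha h$ entries are strictly below it, and at least $\alpha h$ entries are at most it. The quantile of an empty list is $0$.

We use Hoeffding's inequality \cite{Hoeffding} in the following form. Draw $h$ numbers without replacement from a finite population in $[0,1]$ with mean $\mu$. Their average is below $\mu-t$ with probability at most $e^{-2t^2h}$, and it is above $\mu+t$ with probability at most $e^{-2t^2h}$.

\subsection{Orderings}

Fix an ordering of $V$, and let $P_z$ be the set of elements before $z$. For $v\ne z$ let
\[
a(z,v)=d(z,v\mid P_z-v).
\]
If the elements of $V-v$ are added in order, then $2a(z,v)$ is the drop in the marginal value of $v$ caused by $z$. By the chain rule,
\begin{equation}\label{eq:total}
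\sum_{z\ne v}a(z,v)=f(v).
\end{equation}

We also need a version of $a(z,u)$ that ignores the position of a third element $v$. For distinct $z,u,v$ let
\[
a_v(z,u)=\begin{cases}
d(z,u\mid P_z-v)&\text{if $u$ comes after $z$,}\\
d(z,u\mid P_z+v-u)&\text{if $u$ comes before $z$.}
\end{cases}
\]
Two facts follow directly from the definitions.
\begin{itemize}
\item[(F1)] The numbers $a(z,v)$ and $a_v(z,u)$ depend only on the ordering of $V-v$.
\item[(F2)] If $u$ and $v$ both come after $z$, or both come before $z$, then $a_v(z,u)=a(z,u)$.
\end{itemize}

\section{From an ordering to a hypergraph}\label{sec:hyper}

This section uses no randomness. Fix an ordering of $V$, an interval $Q$ of $q$ consecutive elements, and a parameter $0<\eta<1/3$.

\mypara{The hypergraph:}
For $z\notin Q$, let $\ell(z)$ be the $\eta$-quantile of the list $(a(z,u))_{u\in Q}$. For $t\ge\ell(z)$ let
\[
e(z,t)=\{z\}\cup\{u\in Q: a(z,u)>t\}.
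\]
The edges of $H$ are the distinct sets $e(z,t)$ with at least two elements. The capacity of an edge is the length of the interval of values $t$ that produce it. There are at most $nq$ edges. Each contains at most $(1-\eta)q$ elements of $Q$, and
\begin{equation}\label{eq:deg}
\deg_H(v)=\sum_{z\notin Q}\bigl(a(z,v)-\ell(z)\bigr)^+\qquad\text{for }v\in Q.
\end{equation}

\mypara{The error term:}
For distinct $v,z\in Q$, form two lists of the numbers $a_v(z,u)$. One ranges over the $u\in Q-v$ after $z$, and the other over the $u\in Q-v$ before $z$. If either list has fewer than six entries, let $w_v(z)=\infty$. Otherwise let $w_v(z)$ be the larger of the $\frac13$-quantiles of the two lists. Define
\[
r(v)=\sum_{z\in Q-v}\bigl(a(z,v)-w_v(z)\bigr)^+ .
\]
The hypergraph $H$ and all the numbers $r(v)$ can be computed from $O(n^3)$ queries that depend only on the ordering and on $Q$.

\begin{definition}
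The interval $Q$ is \emph{$S$-light} if its first six and last six elements are outside $S$, and in every prefix and every suffix of $Q$ at least a third of the elements are outside $S$.
\end{definition}

\begin{theorem}\label{thm:compare}
If $Q$ is $S$-light, then every $v\in S\cap Q$ satisfies
\[
c(\delta_H(S))-\deg_H(v)\le f(S)-f(v)+r(v).
\]
\end{theorem}

The proof divides $f(S)$ between the elements outside $Q$ and those inside. For $z\notin Q$, let $m(z)$ be the maximum of $a(z,u)$ over the $u\in Q$ that $S$ separates from $z$. Let $m(z)=0$ if there is no such $u$. The set $e(z,t)$ crosses $S$ exactly when $t<m(z)$, so
\begin{equation}\label{eq:cut}
c(\delta_H(S))=\sum_{z\notin Q}\bigl(m(z)-\ell(z)\bigr)^+ .
\end{equation}
For any interval $K$, let $\Phi(K)=d(K\cap S,\,K\setminus S\mid P)$, where $P$ is the set of elements before $K$.

\begin{lemma}\label{lem:outside}
$f(S)\ge\Phi(Q)+\sum_{z\notin Q}m(z)$.
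\end{lemma}
\begin{proof}
We have $\Phi(V)=f(S)$. Shrink $V$ to $Q$ by removing one end element at a time. It suffices to show that $\Phi(K)-\Phi(K-z)\ge m(z)$ whenever $K\supseteq Q$ is an interval and $z\notin Q$ is one of its ends.

Let $P$ be the set before $K$. Let $B$ consist of the elements of $K$ that $S$ separates from $z$, and let $A=(K-z)\setminus B$. If $z$ is the first element of $K$, then $P_z=P$, and the chain rule gives
\[
\Phi(K)=d(z,B\mid P)+d(A,B\mid P+z)=d(z,B\mid P)+\Phi(K-z).
\]
If $z$ is the last element, then $P_z=P\cup A\cup B$, and
\[
\Phi(K)=d(A,B\mid P)+d(z,B\mid P\cup A)=\Phi(K-z)+d(z,B\mid P\cup A).
\]
Apply the first inequality of \eqref{eq:single} in the first case and the second inequality in the second. In both cases $\Phi(K)-\Phi(K-z)$ is nonnegative and is at least $d(z,u\mid P_z-u)=a(z,u)$ for every $u\in B$.
\end{proof}

In the next lemma, an element $z\in S$ may be charged to any element $u\in Q\setminus S$, whatever the relative positions of $z$, $u$ and $v$. This freedom is what will make $r(v)$ small.

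\begin{lemma}\label{lem:inside}
Let $v\in S\cap Q$, and suppose $T=Q\setminus S$ is nonempty. Then
\[
\Phi(Q)\ge\sum_{z\in T}a(z,v)+\sum_{z\in (S\cap Q)-v}\ \max_{u\in T}a_v(z,u).
\]
\end{lemma}
\begin{proof}
Let $P$ be the set before $Q$. For a prefix $K$ of $Q-v$, put $A=K\cap S$ and $D=K\cap T$, and define
\begin{align}
\Psi(K)&=d(A,T\mid P)+d(v,D\mid P\cup A)\label{eq:psi1}\\
&=d(A,T\setminus D\mid P\cup D)+d(A+v,D\mid P).\label{eq:psi2}
\end{align}
The two expressions agree because, by the chain rule, each equals
\[
d(A,D\mid P)+d(A,T\setminus D\mid P\cup D)+d(v,D\mid P\cup A).
\]
We have $\Psi(\emptyset)=0$, and \eqref{eq:psi2} gives $\Psi(Q-v)=\Phi(Q)$. Now extend $K$ by the next element $z$ of $Q-v$. Note that $P_z-v=P\cup A\cup D$.

\smallskip\noindent{\bf Case 1:} $z\in T$. By \eqref{eq:psi1}, $\Psi$ increases by $d(v,z\mid P\cup A\cup D)=a(z,v)$.

\smallskip\noindent{\bf Case 2:} $z\in S$. By \eqref{eq:psi2}, $\Psi$ increases by
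\[
d(z,T\setminus D\mid P\cup A\cup D)+d(z,D\mid (P\cup A)+v).
\]
Both terms are nonnegative. Let $u\in T$. If $u$ comes after $z$, then $u\in T\setminus D$, and by \eqref{eq:single} the first term is at least $d(z,u\mid P_z-v)$. If $u$ comes before $z$, then $u\in D$, and by \eqref{eq:single} the second term is at least $d(z,u\mid P_z+v-u)$. So the increase is at least $a_v(z,u)$.

\smallskip Summing the increases proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
First consider $z\notin Q$. If $z\notin S$, then $m(z)\ge a(z,v)$. If $z\in S$, then $m(z)\ge\ell(z)$, because $|Q\setminus S|\ge q/3$ while fewer than $\eta q$ elements $u\in Q$ have $a(z,u)<\ell(z)$. In both cases
\[
m(z)=\bigl(m(z)-\ell(z)\bigr)^++\min\{m(z),\ell(z)\}\ge\bigl(m(z)-\ell(z)\bigr)^++\min\{a(z,v),\ell(z)\}.
\]
Summing, and using \eqref{eq:deg} and \eqref{eq:cut},
\begin{equation}\label{eq:out}
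\sum_{z\notin Q}m(z)\ge c(\delta_H(S))+\sum_{z\notin Q}a(z,v)-\deg_H(v).
\end{equation}

Next consider $z\in(S\cap Q)-v$. Since $Q$ is $S$-light, both lists in the definition of $w_v(z)$ have at least six entries. Each list is indexed by a prefix or a suffix of $Q$, possibly with the element $v\in S$ removed. Hence at least a third of its indices are outside $S$, and one of these has an entry that is at least the $\frac13$-quantile. It follows that $\max_{u\in Q\setminus S}a_v(z,u)\ge w_v(z)$. By Lemma~\ref{lem:inside},
\begin{equation}\label{eq:in}
\Phi(Q)\ge\sum_{z\in Q-v}\min\{a(z,v),w_v(z)\}=\sum_{z\in Q-v}a(z,v)-r(v).
\end{equation}
Add \eqref{eq:out} and \eqref{eq:in}, and apply Lemma~\ref{lem:outside} and \eqref{eq:total}. This gives
\[
f(S)\ge c(\delta_H(S))+f(v)-\deg_H(v)-r(v).\qedhere
\]
\end{proof}

\section{Random contraction in one round}\label{sec:contract}

We now prove Theorem~\ref{thm:contract}. The algorithm is in Figure~\ref{fig:contract}. The constants are fixed in the following order. Lemma~\ref{lem:light} supplies an absolute constant $p_0\in(0,1)$. We then fix $\eta\le p_0/10^4$ with $1/\eta$ an integer. Finally, we take $N_0$ sufficiently large in terms of $\eta$.

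\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\textsc{Contract}$(f,U)$
\begin{enumerate}\itemsep0pt
\item Let $N=|U|$, $k=\eta^{-3}$ and $q=\lfloor N/k\rfloor$. Order $V$ by placing $V\setminus U$ first, in a fixed order, and then $U$ in uniformly random order.
\item Pick $i\in\{1,\dots,k\}$ uniformly. Let $Q$ consist of positions $(i-1)q+1,\dots,iq$ in the order of $U$.
\item Compute $H$ and $r$ as in Section~\ref{sec:hyper}. Let $G=\{v\in Q: r(v)\le\frac\eta4\deg_H(v)\}$. If $|G|<(1-\frac\eta4)q$, return the partition into singletons.
\item Let $W$ consist of the $\lceil\eta q/8\rceil$ elements of $G$ of smallest degree in $H$. Let $\theta=\max_{v\in W}\deg_H(v)$.
\item Toss a fair coin. If it shows heads, or if $\theta=0$, let $\mathcal F=\{W\}$. Otherwise put each edge $e$ of $H$ in $\mathcal F$ independently with probability $p_e=\frac12\min\{1,c(e)/\theta\}$.
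\item Return the connected components of the hypergraph $(V,\mathcal F)$.
\end{enumerate}
\end{minipage}}
\caption{One contraction step. All queries are made in Step 3.}\label{fig:contract}
\end{figure}

\subsection{Properties of a random interval}

\begin{lemma}\label{lem:light}
There is a constant $p_0>0$, independent of $\eta$, such that the following holds for all sufficiently large $N$. If $|S\cap U|\le N/2$, then $Q$ is $S$-light with probability at least $p_0$.
\end{lemma}
\begin{proof}
Fix an integer $b\ge6$ with $\sum_{h>3b}e^{-h/100}\le1/4$. The interval $Q$ is a uniformly random sequence of $q$ distinct elements of $U$. For large $N$ we have $q>2b$, and the first $b$ and last $b$ elements of $Q$ are all outside $S$ with probability at least $3^{-2b}$. Condition on any such choice of these $2b$ elements. The other positions of $Q$ are then filled from a population in which at least a $0.49$ fraction is outside $S$.

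A prefix or suffix of length at most $3b$ already satisfies the requirement. One of length $h>3b$ has at least $h-2b\ge h/3$ unconditioned positions. It can fail only if less than a third of these hold elements outside $S$. By Hoeffding's inequality this has probability at most $\exp(-2(0.15)^2h/3)\le e^{-h/100}$. A union bound over prefixes and suffixes shows that $p_0=3^{-2b}/2$ works.
\end{proof}

The next lemma does not involve $S$. Its proof measures $r(v)$ and $\deg_H(v)$ against the same $k$ numbers, one for each possible interval.

\begin{lemma}\label{lem:good}
For all sufficiently large $N$ and every $v\in U$, we have $\Pr[v\notin G\mid v\in Q]\le1030\,\eta^2$.
\end{lemma}
\begin{proof}
Let $\pi$ be the order of $U-v$. The order $\pi$, the position of $v$ and the index $i$ are independent. The event $v\in Q$ depends only on the last two, and it has probability $q/N$ for each value of $i$. We condition on this event throughout. Then $\pi$ and $i$ remain independent and uniform.

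For $1\le j\le k$, let $K_j$ consist of positions $(j-1)q+1,\dots,jq-1$ of $\pi$. Then $Q-v=K_i$. The set $K_j$ lies before $Q$ if $j<i$, and after $Q$ if $j>i$.

For $z\in U-v$, let $L_{\rm after}(z)$ be the $2\eta$-quantile of the numbers $a_v(z,u)$ over all $u\in U-v$ after $z$. Define $L_{\rm before}(z)$ in the same way from the $u\in U-v$ before $z$. Put
\[
L(z)=\max\{L_{\rm after}(z),L_{\rm before}(z)\},\qquad g_j=\sum_{z\in K_j}\bigl(a(z,v)-L(z)\bigr)^+ .
\]
By (F1), these numbers depend only on $\pi$. Consider three events.
\begin{itemize}
\item[(a)] $\ell(z)\le L(z)$ for all $j\neq i$ and all $z\in K_j$.
\item[(b)] $w_v(z)\ge L(z)$ for all $z\in K_i$.
\item[(c)] $g_i\le\frac\eta4\sum_{j\ne i}g_j$.
\end{itemize}
By \eqref{eq:deg}, event (a) gives $\deg_H(v)\ge\sum_{j\ne i}g_j$. Event (b) gives $r(v)\le g_i$. So the three events together imply $v\in G$. We bound their failure probabilities.

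For (a) and (b) we use the following observation. Fix $i$ and a position in $\pi$, and let $z$ be the element in that position. Condition on $\pi$ up to and including $z$. This determines the numbers $a_v(z,u)$ for all later $u$, and hence $L_{\rm after}(z)$. The later elements are still in uniformly random order. Likewise, conditioning on $\pi$ from $z$ onwards determines the set $P_z+v$. It therefore determines $a_v(z,u)$ for all earlier $u$, and hence $L_{\rm before}(z)$, while the earlier elements of $\pi$ are still in uniformly random order.

\smallskip\noindent{\bf Event (a).} Let $z$ occupy a given position of $K_j$ with $j<i$. The set $K_i$ is a uniform sample of $q-1$ of the elements after $z$. At least a $2\eta$ fraction of those elements satisfy $a_v(z,u)\le L_{\rm after}(z)$. Except with probability $e^{-\eta^2(q-1)/2}$, at least $\frac32\eta(q-1)\ge\eta q$ elements of $K_i$ satisfy it. By (F2), $a_v(z,u)=a(z,u)$ for $u\in K_i$, so in that case $\ell(z)\le L_{\rm after}(z)$. The case $j>i$ is the same with $L_{\rm before}(z)$. Hence (a) fails with probability at most $Ne^{-\eta^2(q-1)/2}$, which is at most $\eta^2$ for large $N$.

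\smallskip\noindent{\bf Event (b).} Let $h\ge6$, and let $z\in K_i$ be followed by exactly $h$ elements of $K_i$. Suppose the $\frac13$-quantile of their values $a_v(z,u)$ is below $L_{\rm after}(z)$. Then at least $\lceil h/3\rceil$ of these values are strictly below $L_{\rm after}(z)$. Less than a $2\eta$ fraction of all the elements after $z$ have such a value. So this happens with probability at most $2^h(2\eta)^{h/3}=(16\eta)^{h/3}$. The same bound holds for the element preceded by exactly $h$ elements of $K_i$, with $L_{\rm before}$ in place of $L_{\rm after}$. If none of these events occurs, then (b) holds, since $w_v(z)=\infty$ whenever a list has fewer than six entries. As $\eta\le1/128$, event (b) fails with probability at most
\[
2\sum_{h\ge6}(16\eta)^{h/3}\le4(16\eta)^2=1024\,\eta^2 .
\]

\smallskip\noindent{\bf Event (c).} Fix $\pi$. An index $i$ that violates (c) has $(1+4/\eta)g_i>\sum_jg_j$. There are at most $1+4/\eta\le5/\eta$ such indices. Since $i$ is uniform and independent of $\pi$, event (c) fails with probability at most $5/(\eta k)=5\eta^2$.
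\end{proof}

\subsection{Sampling the edges}

\begin{lemma}\label{lem:sample}
Fix an outcome of Steps 1--3 with $|G|\ge(1-\frac\eta4)q$. Suppose that
\begin{equation}\label{eq:hyp}
c(\delta_H(S))<(1+\tfrac\eta4)\deg_H(v)\qquad\text{for every }v\in G\cap S.
\end{equation}
Then with probability at least $\eta/256$, no set of $\mathcal F$ crosses $S$ and the sets of $\mathcal F$ cover at least $\eta q/32$ elements.
\end{lemma}
\begin{proof}
For large $N$ we have $2\le|W|\le\eta q/4$. If $W\cap S=\emptyset$, the conclusion holds whenever the coin shows heads.

Otherwise, \eqref{eq:hyp} for an element of $W\cap S$ gives $c(\delta_H(S))<(1+\frac\eta4)\theta$. In particular $\theta>0$. Suppose the coin shows tails. The probabilities $p_e$ of the crossing edges sum to at most $1$, and $1-p\ge4^{-p}$ for $0\le p\le\frac12$. So with probability at least $1/4$, no crossing edge is chosen.

For $v\in Q$, let $x(v)$ be the total capacity of the crossing edges that contain $v$. Every edge has at most $(1-\eta)q$ elements in $Q$, so
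\[
\sum_{v\in Q}x(v)\le(1-\eta)q\,(1+\tfrac\eta4)\theta\le(1-\tfrac{3\eta}4)q\theta .
\]
Let $v\in G\setminus W$. Its degree is at least $\theta$, so the non-crossing edges containing it have capacity at least $\theta-x(v)$. Their probabilities $p_e$ sum to at least $\frac12(1-x(v)/\theta)$. Since $1-e^{-t/2}\ge t/4$ for $0\le t\le1$, one of them is chosen with probability at least $\frac14(1-x(v)/\theta)$. This bound is trivial when $x(v)>\theta$.

Let $Z$ be the number of elements of $G\setminus W$ covered by chosen non-crossing edges. As $|G\setminus W|\ge(1-\frac\eta2)q$,
\[
\mathbb E[Z]\ge\tfrac14\bigl((1-\tfrac\eta2)q-(1-\tfrac{3\eta}4)q\bigr)=\eta q/16 .
\]
Since $Z\le q$, we get $\Pr[Z\ge\eta q/32]\ge\eta/32$. The crossing and non-crossing edges are chosen independently. The conclusion therefore holds with probability at least $\frac12\cdot\frac14\cdot\frac\eta{32}$.
\end{proof}

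\begin{proof}[Proof of Theorem~\ref{thm:contract}]
The statement is unchanged when $S$ is replaced by its complement, so assume $|S\cap U|\le N/2$. Lemma~\ref{lem:good} gives $\mathbb E|Q\setminus G|\le1030\,\eta^2q$. By Markov's inequality, $|Q\setminus G|>\eta q/4$ with probability at most $4120\,\eta\le p_0/2$. Together with Lemma~\ref{lem:light}, this shows that with probability at least $p_0/2$ the interval $Q$ is $S$-light and $|G|\ge(1-\frac\eta4)q$.

Suppose this happens, and let $v\in G\cap S$. Since $v\in U$, we have $f(S)<f(v)$. Theorem~\ref{thm:compare} gives
\[
c(\delta_H(S))<\deg_H(v)+r(v)\le(1+\tfrac\eta4)\deg_H(v).
\]
So Lemma~\ref{lem:sample} applies. When its conclusion holds, the returned partition preserves $S$. Every set of $\mathcal F$ has at least two elements, so the number of parts is at most $n-\eta q/64\le n-\eta^4N/128$. We may take $\gamma=\min\{p_0\eta/512,\ \eta^4/128\}$.
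\end{proof}

\section{Mincut and extreme sets in $O(\log n)$ rounds}

We run many independent copies of the procedure in Figure~\ref{fig:trial}. Each copy records a list of candidate cuts.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\textsc{Trial}$(f)$

\smallskip
Let $\Pi$ be the partition into singletons, and let $t=\lceil(2/\gamma)\ln n\rceil$. Repeat the following phase $t+1$ times.
\begin{enumerate}\itemsep0pt
\item If $|\Pi|<2N_0$, record every cut that $\Pi$ preserves and stop.
\item Record every part of $\Pi$ and query its value. Let $U$ consist of the $\lceil|\Pi|/2\rceil$ parts of largest value.
\item With probability $1/2$, merge all the parts outside $U$ into one. Otherwise merge parts according to \textsc{Contract}$(f/\Pi,U)$.
\end{enumerate}
\end{minipage}}
\caption{Generating candidates for the extreme sets.}\label{fig:trial}
\end{figure}

\begin{lemma}\label{lem:trial}
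\textsc{Trial} records any given extreme set $S$ with probability at least $(\gamma/2)^t=n^{-O(1)}$.
\end{lemma}
\begin{proof}
Consider a phase that reaches Step 3 with $S$ preserved by $\Pi$ but not yet recorded. Every part inside $S$ is a proper subset of $S$, so its value exceeds $f(S)$.

Suppose all the parts outside $U$ are disjoint from $S$. Then merging them preserves $S$ and removes $\lfloor|\Pi|/2\rfloor-1\ge\gamma|\Pi|/2$ parts. Otherwise some part outside $U$ has value greater than $f(S)$, and hence so does every part in $U$. Then Theorem~\ref{thm:contract} applies to $f/\Pi$.

In either case, with probability at least $\gamma/2$ given the past, the phase preserves $S$ and multiplies $|\Pi|$ by at most $1-\gamma/2$. Since $n(1-\gamma/2)^t\le1$, at most $t$ such phases in a row lead to $S$ being recorded in Step 1 or Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
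Run $\lceil2n(2/\gamma)^t\rceil=n^{O(1)}$ independent trials in parallel, and query all recorded cuts. A given extreme set is missed with probability at most $e^{-2n}$. So with probability at least $1-2^{-n}$, all extreme sets are recorded. Assume that they are.

A recorded cut of least value is then a mincut. To list the extreme sets, discard each recorded cut $X$ for which some recorded $Y\subsetneq X$ has $f(Y)\le f(X)$. No extreme set is discarded. If $X$ is not extreme, take an inclusion-minimal nonempty $Y\subsetneq X$ with $f(Y)\le f(X)$. This $Y$ is extreme, hence recorded, and so $X$ is discarded.

Each phase uses two rounds and $O(n^3)$ queries, so there are $O(\log n)$ rounds and $n^{O(1)}$ queries in all. The remaining work in a phase consists of sampling, sorting, summing and finding connected components. Each of these takes polynomial work and polylogarithmic depth, as does the final filtering.
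\end{proof}

\mypara{Algorithmic applications:}
A family $\mathcal I\subseteq2^V$ is \emph{hereditary} if it is closed under taking subsets. Examples are the sets that obey any number of knapsack constraints with nonnegative weights, and the independent sets of a matroid. We obtain a parallel version of the theorem of Goemans and Soto \cite{GS}.

\begin{corollary}\label{cor:hereditary}
Let $\mathcal I$ be a hereditary family given by a membership oracle. All inclusion-minimal minimizers of $f$ over the cuts in $\mathcal I$ can be found within the bounds of Theorem~\ref{thm:main}, using one further round of membership queries.
\end{corollary}
\begin{proof}
Every nonempty proper subset of such a minimizer lies in $\mathcal I$ and so has larger value. Hence the minimizer is extreme. Conversely, an extreme minimizer is inclusion-minimal. Test all extreme sets for membership and return the members of least value.
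\end{proof}

\begin{corollary}
Consider any class of explicitly described, rational-valued symmetric submodular functions that can be evaluated in NC. For this class, finding a mincut and listing the extreme sets are in RNC.
\end{corollary}
\begin{proof}
The algorithm only adds, compares and takes ratios of rationals of polynomial length, and these operations are in NC. Only the partition is carried from one phase to the next, so lengths do not grow. The random orderings and biased coins can be simulated with polynomially many fair bits, up to exponentially small error.
\end{proof}

This covers hypergraphs of arbitrary rank with binary capacities, connectivity functions of matroids represented over $\mathbb Q$ or a fixed finite field, and nonnegative combinations of polynomially many such functions with binary coefficients.

\section{A lower bound on the number of rounds}

We prove Theorem~\ref{thm:lower} by hiding a random tree whose leaves are the elements of $V$. Each round of queries will reveal only one more level of the tree.

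For an integer $L\ge1$ let
\[
g=10^{L+2},\qquad n=g^{L+1},\qquad \epsilon=3^{-(L+2)},\qquad \tau_j=3^j\epsilon\quad(1\le j\le L+1).
\]
Thus $L=\Theta(\sqrt{\log n})$. The nodes of level $0$ are the elements of $V$. For $j=1,\dots,L+1$, partition the nodes of level $j-1$ uniformly at random into groups of size $g$, and give each group a parent at level $j$. Level $L+1$ has a single node.

Let $\rho_j(s)=\frac12\bigl((|s|-\tau_j)^+\bigr)^2$. This function is convex, even and differentiable. It satisfies $|\rho_j'(s)-s|\le\tau_j$ and $|\rho'_j(s)|\le|s|$. For $1\le h\le L+1$ define
\[
f_h(X)=\min_y\ \sum_{j=1}^{h}\ \sum_{u\text{ at level }j}\ \sum_{u'\text{ child of }u}\rho_j(y_u-y_{u'}).
\]
The minimum is over real labels $y$ of the nodes of level at most $h$, where the leaves in $X$ have label $1$ and the other leaves have label $0$. Clipping the labels to $[0,1]$ does not increase the sum, so the minimum is attained with labels in $[0,1]$.

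\begin{lemma}
Each $f_h$ is symmetric and submodular, with $f_h(\emptyset)=0$. Moreover $\lambda(f_L)=0$ and $\lambda(f_{L+1})>0$.
\end{lemma}
\begin{proof}
The zero labelling gives $f_h(\emptyset)=0$, and replacing $y$ by $1-y$ gives symmetry. For any convex $\rho$,
\[
\rho\bigl(\min(s,s')-\min(t,t')\bigr)+\rho\bigl(\max(s,s')-\max(t,t')\bigr)\le\rho(s-t)+\rho(s'-t'),
\]
because the arguments on the left lie between those on the right and have the same sum. Given optimal labellings for $X$ and $X'$, their pointwise minimum and maximum are labellings for $X\cap X'$ and $X\cup X'$. This proves submodularity.

The leaves below a node of level $L$ form a cut of value zero for $f_L$. If $f_{L+1}(X)=0$, then the labels of any two leaves differ by at most $2\sum_{j=1}^{L+1}\tau_j<1$, so $X$ is $\emptyset$ or $V$.
\end{proof}

The \emph{density} of $X$ at a node is the fraction of the leaves below it that belong to $X$. Call $X$ \emph{$h$-balanced} if its density at every node of level $h$ is within $\epsilon$ of $|X|/n$.

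\begin{lemma}\label{lem:balanced}
If $1\le h\le L$ and $X$ is $h$-balanced, then $f_h(X)=f_L(X)=f_{L+1}(X)$.
\end{lemma}
\begin{proof}
Take an optimal labelling $y$ for $f_h(X)$ with labels in $[0,1]$. Let $u$ be a node of level $j$, where $1\le j\le h$. The derivative of the sum with respect to $y_u$ vanishes. The term joining $u$ to its parent, if present, contributes at most $1$ in absolute value. Hence $y_u$ is within $\tau_j+1/g$ of the average label of its $g$ children.

By induction, the label of a node of level $h$ is within $\sum_{j\le h}(\tau_j+1/g)$ of its density. Since $1/g\le\epsilon$, its distance from $|X|/n$ is at most
\[
(h+1)\epsilon+\tfrac12(3^{h+1}-3)\epsilon\le\tau_{h+1}.
\]
Giving every node above level $h$ the label $|X|/n$ therefore adds no cost. So $f_{L+1}(X)\le f_h(X)$. The inequalities $f_h\le f_L\le f_{L+1}$ hold by definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
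Suppose the algorithm uses at most $L$ rounds and $M$ queries, where $\log M=(\log n)^{O(1)}=L^{O(1)}$. Consider a simulated run in which round $h$ is answered by $f_h$.

In this run, the queries of round $h$ depend only on the algorithm's coins and on the levels below $h$. Condition on these, and let $X$ be one of the queries. Its density at a given node of level $h$ is the average of $g$ densities drawn without replacement from level $h-1$. The mean density at that level is $|X|/n$. By Hoeffding's inequality and a union bound, every query of every round $h$ is $h$-balanced, except with probability
\[
2Mn\,e^{-2g\epsilon^2}=2Mn\exp\bigl(-2(10/9)^{L+2}\bigr)=o(1).
\]
When they are all balanced, Lemma~\ref{lem:balanced} shows that the real runs on $f_L$ and on $f_{L+1}$ both coincide with the simulated run. Averaged over the tree, the acceptance probabilities on the two functions thus differ by $o(1)$. A correct algorithm makes them differ by at least $1/3$, a contradiction for large $L$.

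For other values of $n$, take the largest $L$ that fits. Join each spare element to one fixed element by a graph edge of capacity $1$. This adds a known function and does not change whether $\lambda$ is zero.
\end{proof}

\section{Concluding Remarks}

Several questions remain open. The first is whether polylogarithmically many rounds can be achieved with a small polynomial number of queries, such as $\tilde O(n^3)$. Each of our trials has about that cost, and the large exponent comes entirely from the number of trials. The second is whether randomness is needed. For graphs it is not \cite{KM}, but Lemma~\ref{lem:good} conditions on long prefixes of the ordering, so limited independence does not obviously suffice. The third is to close the gap between $\sqrt{\log n}$ and $\log n$ rounds.

Finally, Theorem~\ref{thm:main} finds all inclusion-minimal mincuts, but not a representation of all mincuts as in \cite{CX,Xu}. Computing such a representation in parallel appears to require a version of Theorem~\ref{thm:contract} that handles ties between $f(S)$ and the singleton values.

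\end{document}
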